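# Scattering for the defocusing nonlinear Schrödinger equation at and below the Strauss exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a monotonicity formula for the defocusing mass-subcritical NLS that improves the pseudoconformal law by a power of time. It gives large-data asymptotic completeness in $\Sigma$ for a range of powers below the Strauss exponent, in every dimension. For the three-dimensional quadratic equation we prove global well-posedness and asymptotic completeness in the scale-critical weighted space, without smallness, symmetry or a priori bounds. Finally, we show that scattering in $\Sigma$ fails for generic data when $2/d<p<4/(d+2)$.

## 1. Introduction

We study
$$iu_t+\tfrac12\Delta u=|u|^pu,\qquad x\in\mathbb R^d,\quad 0<p<4/d. \tag{1.1}$$
Write $S(t)=e^{it\Delta/2}$, $J(t)=x+it\nabla$, $\Sigma=\{f\in H^1:xf\in L^2\}$ and $\dot\Sigma^s=L^2(|x|^{2s}dx)$. A solution *scatters in* $X$ if $S(-t)u(t)$ has limits $u_\pm$ in $X$ as $t\to\pm\infty$. The Strauss exponent $\gamma(d)$ is the positive root of $dp^2+(d-2)p=4$.

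### Previous results

*Data in $\Sigma$.* For $p>2/d$, every solution scatters in $L^2$ (Tsutsumi–Yajima [TY]) and in $H^1$ (Burq–Georgiev–Tzvetkov–Visciglia [BGTV]). For $p>\max(2/d,4/(d+2))$, the wave operators $u_\pm\mapsto u(0)$ exist on $\Sigma$, and small solutions scatter in $\Sigma$ (Cazenave–Weissler [CW]).

Scattering in $\Sigma$ for *all* data was known only for $p\ge\gamma(d)$, by work of Tsutsumi [T], Cazenave–Weissler [CW] and Nakanishi–Ozawa [NO]. Below $\gamma(d)$, the available results concern small or special data, or are conditional; see [BFGV] for recent ones. The question whether $u_\pm\in\Sigma$ for all $p>2/d$ is raised in [BGTV].

*Critical data.* The space $\dot\Sigma^s$ is scale invariant for $s=2/p-d/2$. Killip, Masaki, Murphy and Visan [KMMV] proved scattering in it, assuming an a priori bound on the critical norm. For $d=3$ and $1\le p<4/3$, Guo, Shen and Yang [GSY] proved scattering under the additional hypothesis $xu_0\in L^2$.

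For $d=3$, $p=1$, global existence is known for radial critical data (Shen–Wu [SW]), and existence on $(0,\infty)$ for radial final data (Guo–Shen–Wu–Yang [GSWY]). Asymptotic completeness in $\dot\Sigma^{1/2}$ is conjectured in [GSWY, Remark 1.7].

### New results

The pseudoconformal law gives $\|J(t)u\|_2^2\lesssim t^{(4-dp)/2}$. We improve the exponent.

**Theorem 1.** Let $1/d\le p<4/d$, $p\le3$ and $u_0\in\Sigma$. Then for $0<t_0\le t$,
$$\|J(t)u(t)\|_2^2\le 4\Big(\frac t{t_0}\Big)^{\frac{4-dp}3}\Big(\|J(t_0)u(t_0)\|_2^2+\frac{4t_0^2}{p+2}\|u(t_0)\|_{p+2}^{p+2}\Big).$$

Let $p_*(d)$ be the positive root of $2dp^2+(3d-2)p=12$. Then $p_*(d)<\gamma(d)$ for every $d$.

| $d$ | 1 | 2 | 3 |
|---|---|---|---|
| $\gamma(d)$ | 2.562 | 1.414 | 1 |
| $p_*(d)$ | 2.212 | 1.303 | 0.946 |

**Theorem 2.** Let $d\ge1$ and $p_*(d)<p<4/d$. Every solution with $u_0\in\Sigma$ scatters in $\Sigma$. Thus the wave operators are bijections of $\Sigma$.

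The next theorem proves the conjecture of [GSWY].

**Theorem 3.** Let $d=3$ and $p=1$. For every $u_0\in\dot\Sigma^{1/2}$, the solution is global and scatters in $\dot\Sigma^{1/2}$. The maps $u_0\mapsto u_\pm$ are bijections of $\dot\Sigma^{1/2}$.

The last theorem answers the question of [BGTV] in the negative. It also shows that the small-data threshold $4/(d+2)$ is sharp for the defocusing equation.

**Theorem 4.** Let $d\ge3$ and $2/d<p<4/(d+2)$. For all $u_0$ in a dense $G_\delta$ subset of $\Sigma$, the $L^2$ scattering state satisfies $xu_+\notin L^2$.

We do not claim that $p_*(d)$ is optimal. The remaining short-range powers in $\Sigma$, and the critical problem for other $(d,p)$, are left open.

### Methods

For Theorem 1 we add to the pseudoconformal energy a virial term whose weight solves a Monge–Ampère equation built from $|u|^2$. The weight is the transport potential of one step of the Jordan–Kinderlehrer–Otto scheme [JKO]. Transport potentials were used as multipliers in gas dynamics by Serre [Se], and our treatment of the pressure is McCann's displacement convexity [Mc]. The main new point is that, for this weight, the quantum pressure also has a favorable sign. We prove this by differentiating the Monge–Ampère equation twice, in the manner of Caffarelli and Kolesnikov (see [K]).

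Theorem 3 uses a scale-invariant version of the I-method [CKSTT], with a commutator estimate of Constantin–E–Titi type [CET]. Theorem 4 rests on the quantization of momentum for unimodular functions on a circle.

## 2. Preliminaries

By time reversal it suffices to consider $t>0$. Write $\|\cdot\|=\|\cdot\|_2$, $\delta_yf=f(\cdot-y)-f$, and $\Gamma_r$ for the kernel of $e^{r\Delta}$. Put
$$F(z)=|z|^pz,\quad m=\frac p2,\quad \alpha=2-\frac{dp}2,\quad s=\frac\alpha p,\quad g(t)=t^{-\alpha}.$$
The pseudoconformal transform $U(t,x)=(it)^{-d/2}e^{i|x|^2/2t}\bar u(1/t,x/t)$ satisfies
$$iU_t+\tfrac12\Delta U=gF(U),\qquad S(-t)U(t)=\mathcal F^{-1}\overline{S(-1/t)u(1/t)}. \tag{2.1}$$
In particular $\|\nabla U(t)\|=\|J(1/t)u(1/t)\|$, and scattering becomes convergence at $t=0$.

We call $U$ a *$\Sigma$-solution* if $u_0\in\Sigma$. By the standard theory [C], the map $u_0\mapsto U(1)$ is a homeomorphism of $\Sigma$, and $U,\nabla U,JU$ have locally finite Strichartz norms on $(0,\infty)$. Define
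$$\rho=|U|^2,\quad j=\operatorname{Im}\bar U\nabla U,\quad \Pi=\operatorname{Re}\nabla U\otimes\nabla\bar U,\quad P(\rho)=\tfrac m{m+1}\rho^{m+1},$$
$$K=\tfrac12\|\nabla U\|^2,\qquad V=V(\rho)=\tfrac1{m+1}\int\rho^{m+1},\qquad E=K+gV.$$
Then
$$\rho_t+\operatorname{div}j=0,\qquad j_t+\operatorname{div}\big(\Pi-\tfrac14\nabla^2\rho\big)+g\nabla P=0, \tag{2.2}$$
$$E'=g'V\le0,\qquad (E/g)'=\frac{\alpha K}{tg}\ge0. \tag{2.3}$$

Let $t'<t$. Mass conservation, Hölder's inequality and (2.3) give
$$\Big|\frac d{dt'}\|U(t')-U(t)\|^2\Big|\le2|\langle U_t(t'),U(t)\rangle|\le Cg(t')\frac{E(t)}{g(t)}.$$
So if $\alpha<1$, the $L^2$ limit $U(0)$ exists, as in [TY], and
$$\|U(t)-U(0)\|^2\le Ct^{1-\alpha}T^\alpha E(T)\qquad(t\le T). \tag{2.4}$$
Formulas (2.2)–(2.4) also hold on a circle, and with $g$ replaced by a positive multiple of $t^{-\alpha}$.

Call $(q,\nu)$ *critical* if $\frac1q+\frac d{2\nu}=1$ and $\max(1,\frac d2)<\nu\le\infty$. The associated Strichartz pair $(a,b)$ is given by $\frac1a=\frac12-\frac1{2q}$, $\frac1b=\frac12-\frac1{2\nu}$.

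**Lemma 2.1.** Let $v\in C(I;L^2)$ have locally finite Strichartz norms and satisfy
$$|iv_t+\tfrac12\Delta v|\le\mathcal V|v|+|e|,\qquad e\in L^1L^2.$$
Assume that $\mathcal V$ is a finite sum of terms $\mathcal V_k$, and that for some critical pairs $(q_k,\nu_k)$ one of the following holds:

1. each $\mathcal V_k$ lies in $L^{q_k}_tL^{\nu_k}_x$;
2. $e=0$, $q_k>1$, and each $\mathcal V_k$ is sufficiently small in $L_t^{q_k,\infty}L_x^{\nu_k}$.

Then $S(-t)v(t)$ converges in $L^2$ at the endpoints of $I$. For every $t_0\in I$,
$$\|v\|_{L^\infty L^2}+\sum_k\|v\|_{L^{a_k}L^{b_k}}\le C\big(\|v(t_0)\|+\|e\|_{L^1L^2}\big),$$
where $C$ depends only on the exponents and the norms of the $\mathcal V_k$.

*Proof.* In case 1, divide $I$ into finitely many intervals on which the $\mathcal V_k$ are small, and use the Strichartz and Hölder inequalities.

In case 2, use $L^{q,\infty}\cdot L^{a,2}\subset L^{a',2}$ and the Lorentz Strichartz estimates [NO], [KMMV, §2]. These say that for any non-endpoint admissible pairs, $S(t)$ maps $L^2$ to $L^{a,2}L^b$, and the Duhamel operator maps $L^{\tilde a',2}L^{\tilde b'}$ to $L^\infty L^2\cap L^{a,2}L^b$.

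In both cases, the same estimates on intervals shrinking to an endpoint give convergence. ∎

**Lemma 2.2.** Let $p\le1$, let $U$ solve (2.1), and let $i\Psi_t+\frac12\Delta\Psi=gF(\Psi)+e$. For a real cutoff $\chi(x)$, whenever the terms are finite,
$$\Big|\frac d{dt}\|\chi(U-\Psi)\|\Big|\le g\|\Psi\|_\infty^p\|\chi(U-\Psi)\|+\|\chi e\|+\|\nabla\chi\cdot\nabla(U-\Psi)\|.$$

*Proof.* Use the local mass identity for $U-\Psi$ together with
$$\big|\operatorname{Im}(F(z)-F(\zeta))\overline{(z-\zeta)}\big|=\big||z|^p-|\zeta|^p\big|\,\big|\operatorname{Im}\zeta\overline{(z-\zeta)}\big|\le|\zeta|^p|z-\zeta|^2.$$
The inequality follows from $|x^p-1|\le|x-1|$ for $x\ge0$. ∎

## 3. The monotonicity formula

### 3.1 The weight

In §§3.1–3.2, $\rho$ is any smooth positive function on $\mathbb T=(\mathbb R/L\mathbb Z)^d$, and $\tau>0$. We seek a periodic $\phi$ such that
$$\rho=w^{1/m}\det A,\qquad A:=\mathrm{Id}-\nabla^2\phi>0,\qquad w:=\frac{\phi-\frac12|\nabla\phi|^2}\tau>0. \tag{3.1}$$
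For such $\phi$, the map $x\mapsto y=x-\nabla\phi$ is a diffeomorphism of $\mathbb T$. We regard $w$ and $\sigma=w^{1/m}$ as functions of either variable. Since $\tau\nabla_xw=A\nabla\phi$,
$$\rho\,dx=\sigma\,dy,\qquad \tau\nabla_yw=\nabla\phi,\qquad \tau\nabla_y^2w=A^{-1}-\mathrm{Id}. \tag{3.2}$$
Put $c=1/(m\tau w)$. The cofactor matrix of $A$ is divergence free, so
$$\mathcal Lf:=\operatorname{tr}(A^{-1}\nabla^2f)+c\nabla\phi\cdot\nabla f=\rho^{-1}\operatorname{div}(\rho A^{-1}\nabla f).$$
By (3.2),
$$\nabla_y\log\sigma=c\nabla\phi,\qquad \nabla_y^2\log\sigma=c(A^{-1}-\mathrm{Id})-mc^2\nabla\phi\otimes\nabla\phi.$$
Differentiating $\log\rho=\log\sigma+\log\det A$ twice in $x$ therefore gives
$$-\nabla^2\log\rho=-\mathcal LA+G+c(A^2-A)+mc^2A\nabla\phi\otimes A\nabla\phi, \tag{3.3}$$
where $G_{kl}=\operatorname{tr}(A^{-1}\partial_kA\,A^{-1}\partial_lA)$ is a nonnegative matrix.

**Lemma 3.1.** Problem (3.1) has a unique smooth solution, which depends smoothly on $(\rho,\tau)$. If $-\nabla^2\log\rho\le M\,\mathrm{Id}$, then every eigenvalue $a$ of $A$ satisfies
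$$a^2-a\le m\tau M\|\rho\|_\infty^m. \tag{3.4}$$

*Proof.* We first derive a priori bounds. By (3.2), $\det A\ge1$ at a maximum of $w$ and $\det A\le1$ at a minimum. Hence $\min\rho\le\sigma\le\max\rho$.

Choose $x$ and a unit vector $e$ maximizing $A(x)e\cdot e$. There $\mathcal L(Ae\cdot e)\le0$, so (3.3) gives (3.4). Since $\det A=\rho/\sigma$ is bounded below, so is $A$. Periodicity then bounds $\nabla\phi$, and hence $\phi=\tau w+\frac12|\nabla\phi|^2$. The Evans–Krylov and Schauder estimates [GT, Ch. 17] bound all higher derivatives.

The linearization of $\log\sigma+\log\det A$ in $\phi$ is $-\mathcal L+c$, which is invertible. Existence and smooth dependence follow by the continuity method, starting from $\rho=1$, $\phi=\tau$.

For uniqueness, suppose that $\phi_1-\phi_2$ has a positive maximum. There $w_1>w_2$ and $A_1\ge A_2$, contradicting (3.1). ∎

Define
$$W=\int\rho|\nabla\phi|^2dx,\qquad N=\tfrac1{m+1}\int\sigma^{m+1}dy,\qquad D=\tfrac12W+\tau N.$$

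**Lemma 3.2.** We have
$$\int P(\rho)\Delta\phi\le N-V(\rho),\qquad V(\rho)-N\ge W/\tau. \tag{3.5}$$
If $m\le1$, or if $d=1$ and $m\le3/2$, then also
$$Q:=-\int\rho\,A:\nabla^2\log\rho\ge0. \tag{3.6}$$

*Proof.* For a positive matrix $B$, we have $(\det B)^{-m}\ge1-m\operatorname{tr}(B-\mathrm{Id})$. Taking $B=A$ in $N=\frac1{m+1}\int\rho^{m+1}(\det A)^{-m}dx$ gives the first inequality. Taking $B=A^{-1}$ and using (3.2) gives
$$V(\rho)\ge N-\frac{m\tau}{m+1}\int w^{1+1/m}\Delta_yw\,dy=N+\tau\int\sigma|\nabla_yw|^2dy=N+\frac W\tau.$$

For (3.6), contract (3.3) with $\rho A$ and integrate. We have $A:G\ge0$ and
$$-\int\rho A:\mathcal LA=\sum_{k,l}\int\rho A^{-1}\nabla A_{kl}\cdot\nabla A_{kl}\ge0.$$
Consequently,
$$Q\ge\int\rho\big[c\operatorname{tr}(A^3-A^2)+mc^2A^3\nabla\phi\cdot\nabla\phi\big]dx. \tag{3.7}$$
Put $n=1/m$. If $n\ge1$, use $a^3-a^2\ge1-a^{-1}$ for $a>0$ to obtain
$$Q\ge-n\int w^{n-1}\Delta_yw\,dy=n(n-1)\int w^{n-2}|\nabla_yw|^2dy\ge0.$$

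Now let $d=1$ and $2/3\le n<1$. With $B=A^{-1}=1+\tau w_{yy}$ and $q=\tau w_y^2/w$, inequality (3.7) reads
$$Q\ge\frac n\tau\int w^{n-1}B^{-3}(1-B+q)\,dy.$$
Add to the integrand the derivative of the periodic Lipschitz function $\tau w^{n-1}w_y\min(1,q^{-1/2})$. After division by $w^{n-1}$, the new integrand is, almost everywhere,
$$\begin{cases}(B-1)(1-B^{-3})+q(B^{-3}-1+n),&q<1,\\ B^{-3}(1-B+q)+(n-\frac12)\sqrt q,&q\ge1.\end{cases}$$
The second expression is at least $(2-B)B^{-3}+\frac16\ge-\frac1{27}+\frac16>0$. In the first, both terms are nonnegative if $B^{-3}\ge\frac13$. Otherwise $B>\frac43$, and their sum is at least $\frac13(1-B^{-3})+B^{-3}-\frac13\ge0$. ∎

### 3.2 Time derivatives

**Lemma 3.3.** Let $\rho$ and $\tau$ be $C^2$ in time, with $\rho_t=-\operatorname{div}j$. Put $I=\int j\cdot\nabla\phi$. Then
$$D'=I+\tau'N,\qquad D''\le\int j_t\cdot\nabla\phi+\int\frac{Aj\cdot j}\rho+\tau''N.$$

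*Proof.* Let $z=\phi_t-\tau'w$. At fixed $y$ we have $\partial_tx=A^{-1}\nabla\phi_t$, and so $\partial_t(\tau w)|_y=\phi_t$. Hence $N'=(m\tau)^{-1}\int\rho z$. Since $\int\rho w=(m+1)N$, we can write $D=\int\rho\phi-m\tau N$. Differentiating this gives the formula for $D'$.

Differentiating (3.1) in time gives $\rho_t=\rho(-\mathcal L\phi_t+cz)$. Multiply by $\phi_t=z+\tau'w$ and integrate:
$$\int j\cdot\nabla\phi_t=\int\rho A^{-1}\nabla\phi_t\cdot\nabla\phi_t+\int\rho cz^2+\tau'N'.$$
Therefore
$$\int j\cdot\nabla\phi_t+\tau'N'\le\int\big(2j\cdot\nabla\phi_t-\rho A^{-1}\nabla\phi_t\cdot\nabla\phi_t\big)\le\int\frac{Aj\cdot j}\rho.$$
This is the claimed bound on $D''=I'+\tau'N'+\tau''N$. ∎

### 3.3 Proof of Theorem 1

Let $U$ be a $\Sigma$-solution and $\kappa=\alpha/3\in(0,\frac12]$. In terms of $U$, the assertion is
$$t_1^{2\kappa}K(t_1)\le4T^{2\kappa}E(T)\qquad(0<t_1\le T). \tag{3.8}$$
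The hypotheses on $p$ ensure that (3.6) applies. Choose
$$\tau(t)=\frac{t^2g(t)}{\kappa(3-5\kappa)},\qquad c_0=(2-2\kappa)(1-2\kappa)\ge0.$$
A direct computation gives $g+\tau''=c_0\tau/t^2$.

**Regularization.** For $\varepsilon>0$, $L\ge1$ and $f\in L^1(\mathbb R^d)$, put
$$\tilde f=\sum_{k\in\mathbb Z^d}(e^{\varepsilon\Delta}f)(\cdot+Lk).$$
The functions $\tilde\rho,\tilde j,\tilde\Pi,\tilde P$ are smooth on $\mathbb T$ and satisfy (2.2). We may assume $U\ne0$, so that $\tilde\rho>0$. For a vector $e$, we have $\bar U\partial_eU=\frac12\partial_e\rho+ij\cdot e$. The Cauchy–Schwarz inequality thus gives
$$\tilde\Pi\ge\frac{\tilde j\otimes\tilde j}{\tilde\rho}+\frac{\nabla\tilde\rho\otimes\nabla\tilde\rho}{4\tilde\rho}. \tag{3.9}$$
Also $\int_{\mathbb T}\operatorname{tr}\tilde\Pi=2K$.

Let $\phi,W,N,D,I$ be associated with $\tilde\rho,\tilde j,\tau$. Since $\tilde\rho$ is a superposition of Gaussians, $-\nabla^2\log\tilde\rho\le\mathrm{Id}/2\varepsilon$. Moreover $\tilde\rho$ is bounded independently of $L$. By (3.4), on $[t_1,T]$,
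$$-C_\varepsilon\le\Delta\phi\le d,\qquad C_\varepsilon\text{ independent of }L.$$

Let $V_\varepsilon=V(e^{\varepsilon\Delta}\rho)$ on $\mathbb R^d$, and $\tilde V=V(\tilde\rho)$ on $\mathbb T$. Let $P^*$ be the periodization of $P(e^{\varepsilon\Delta}\rho)$. By Jensen's inequality, $\tilde P-P^*$ is nonnegative, with integral $m(V-V_\varepsilon)$. By superadditivity, $P(\tilde\rho)-P^*$ is nonnegative, with integral $m(\tilde V-V_\varepsilon)$. Hence (3.5) gives
$$\int\tilde P\Delta\phi\le N-V+\omega, \tag{3.10}$$
where
$$\omega=(dm+1)(V-V_\varepsilon)+(mC_\varepsilon+1)(\tilde V-V_\varepsilon)\ge|V-\tilde V|.$$
By dominated convergence,
$$\tilde V=\tfrac1{m+1}\int_{\mathbb R^d}\tilde\rho^{\,m}e^{\varepsilon\Delta}\rho\to V_\varepsilon\qquad(L\to\infty).$$
Thus $\omega\to0$, pointwise and in $L^1[t_1,T]$, if we let first $L\to\infty$ and then $\varepsilon\to0$.

**Monotonicity.** By (2.2) and (3.9),
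$$\begin{aligned}\int\tilde j_t\cdot\nabla\phi&=\int(\mathrm{Id}-A):\big(\tilde\Pi-\tfrac14\nabla^2\tilde\rho\big)+g\int\tilde P\Delta\phi\\&\le2K-\int\frac{A\tilde j\cdot\tilde j}{\tilde\rho}-\frac Q4+g\int\tilde P\Delta\phi.\end{aligned}$$
Combine this with Lemma 3.3, (3.6), (3.10) and $\tau N\le D$:
$$D''\le2K-gV+c_0t^{-2}D+g\omega.$$
Define
$$\mathcal M=t^{2\kappa}\Big(E-\frac\kappa tD'-\frac{\kappa(1-2\kappa)}{t^2}D\Big).$$
Since $(t^{2\kappa}E)'=\kappa t^{2\kappa-1}(2K-gV)$, we obtain
$$\mathcal M'=\kappa t^{2\kappa-1}\big(2K-gV-D''+c_0t^{-2}D\big)\ge-\kappa t^{2\kappa-1}g\omega. \tag{3.11}$$

**Coercivity.** Substituting $D'=I+\tau'N$ gives
$$t^{-2\kappa}\mathcal M=K+g(V-N)-\frac{\kappa I}t-\frac{\kappa(1-2\kappa)W}{2t^2}.$$
By (3.9), $I^2\le2KW$, and so $\kappa|I|/t\le K/2+\kappa^2W/t^2$. By (3.5) and $\kappa\le\frac12$,
$$g(\tilde V-N)\ge\kappa(3-5\kappa)\frac W{t^2}\ge\frac{\kappa W}{2t^2}.$$
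These two inequalities imply
$$\tfrac12K-g\omega\le t^{-2\kappa}\mathcal M\le2E+g\omega.$$
Integrate (3.11) over $[t_1,T]$, and let $L\to\infty$ and then $\varepsilon\to0$. This proves (3.8). ∎

## 4. Proof of Theorem 2

The case $d=1$, $p>3$ lies above the Strauss exponent and is covered by [T]. In all other cases, Theorem 1 gives
$$\|\nabla U(t)\|\lesssim t^{-\beta/2}\quad(0<t\le1),\qquad\beta=2\alpha/3.$$
The condition $p>p_*(d)$ is exactly $\beta<1-s$. Equivalently,
$$\alpha+\frac{p\beta}2<1-\frac{(d-2)p}4. \tag{4.1}$$
We claim that $g|U|^p\in L^q((0,1);L^\nu)$ for some critical pair.

If $d\ge3$, use $\|U\|_r\lesssim t^{-\beta/2}$ with $r=2d/(d-2)$, and take $\nu=r/p$. The right side of (4.1) is then $1/q$, which proves the claim. If $d=2$, the same argument works with a large finite $r$.

If $d=1$, then $s<1/2$, so we may increase $\beta$ to arrange $1/2<\beta<1-s$. Let $n(t)=\Gamma_t*\rho(t)$. Then $n_t=\partial_x\Gamma_t*(\rho_x-j)$, and Cauchy–Schwarz gives
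$$|n_t|\lesssim n^{1/2}t^{-3/4}\|U_x\|.$$
Integrating from $t=1$ gives $n^{1/2}\lesssim t^{1/4-\beta/2}$. Since $|U|\le n^{1/2}+Ct^{1/4}\|U_x\|$, the same bound holds for $\|U\|_\infty$. Now (4.1) gives $g|U|^p\in L^1L^\infty$.

Finally, apply Lemma 2.1 to $U$, $\nabla U$ and $JU$, with $\mathcal V=Cg|U|^p$. It follows that $S(-t)U(t)$ converges in $\Sigma$ as $t\to0$. By (2.1), $u$ scatters in $\Sigma$. ∎

## 5. Proof of Theorem 3

Here $d=3$, $F(z)=|z|z$ and $g=t^{-1/2}$. We use the following local theory ([Ma], [KMMV, §2]). A datum for $S(-t)u$ in $\dot\Sigma^{1/2}$, prescribed at a finite or infinite time, determines a unique maximal solution in a Strichartz class, with $S(-t)u$ continuous in $\dot\Sigma^{1/2}$. The solution exists on any interval where the Strichartz norm of the free evolution is small. In particular, it extends past any finite time at which $S(-t)u(t)$ converges in $\dot\Sigma^{1/2}$.

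It therefore suffices to prove the following.

**Proposition 5.1.** Let $U\in C((T_-,T_+);\dot H^{1/2})$ solve (2.1), where $0\le T_-<T_+\le\infty$. Then $S(-t)U(t)$ converges in $\dot H^{1/2}$ at both endpoints.

Indeed, convergence at $T_-$ gives global existence and scattering. Convergence at $T_+$ shows that the solution with any prescribed $u_+$ extends to time $0$.

We have $U\in C_tL^3$, $F(U)\in C_tL^{3/2}$ and $\delta_yU\in C_tL^2$. Thus $\delta_yU$ has locally finite Strichartz norms, and
$$|(i\partial_t+\tfrac12\Delta)\delta_yU|\le Cg\,(|U|+|U(\cdot-y)|)\,|\delta_yU|. \tag{5.1}$$
Recall that $\|f\|_{\dot H^{1/2}}^2=C\int\|\delta_yf\|^2|y|^{-4}dy$. By dominated convergence in $y$, **it is enough to verify one of the hypotheses of Lemma 2.1 for $g|U|$ near each endpoint.** Fix $t_0\in(T_-,T_+)$.

### 5.1 The lower endpoint

Let $\Lambda\ge8$ be a large parameter. Implicit constants below do not depend on $\Lambda$ or $U$. Put
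$$R=t/\Lambda^2,\qquad U_r=e^{r\Delta}U,\qquad V_r=\tfrac23\|U_r\|_3^3,\qquad E_r=\tfrac12\|\nabla U_r\|^2+gV_r,$$
and define
$$H(t)=\int_0^R\big(r^{-1/2}-R^{-1/4}r^{-1/4}\big)E_r\,dr,\qquad \mathcal D(t)=\frac{R^{-1/4}}{8t}\int_0^Rr^{-1/4}\|\nabla U_r\|^2dr.$$
We also use
$$a_r^2=\int\Gamma_{2r}(y)\|\delta_yU\|^2dy\sim\int\min(1,r|\xi|^2)|\hat U|^2,\qquad b_r^2=\int\Gamma_{2r}(y)\|\delta_yU\|_3^2dy.$$

By Plancherel's theorem, the kinetic part of $H$ is comparable to $\int\min(R^{1/2}|\xi|^2,|\xi|)|\hat U|^2$. Since $V_r$ decreases in $r$, the potential part lies between $\frac2{3\Lambda}V_R$ and $\frac2{3\Lambda}V_0$. In particular, $H(t_0)\to0$ as $\Lambda\to\infty$. Comparing Fourier symbols also gives
$$\|U-U_R\|_{\dot H^{1/2}}^2\lesssim H,\qquad a_r^2\lesssim r^{1/2}H\quad(r\le R), \tag{5.2}$$
$$t\mathcal D\sim R^{-1/4}\int_0^Rr^{-5/4}a_r^2\,dr\lesssim H. \tag{5.3}$$

Let $\eta\le1$ be a small absolute constant, and take $\Lambda$ so large that $H(t_0)\le\eta/4$. Assume as a bootstrap hypothesis that $H\le\eta$ on $[t_1,t_0]$. On this interval,
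$$\|U\|_3\le\|U_R\|_3+\|U-U_R\|_3\lesssim\Lambda^{1/3}. \tag{5.4}$$

**The derivative of $H$.** Let $\mathcal C_r=e^{r\Delta}F(U)-F(U_r)$. Then $\partial_tE_r=g'V_r+\Phi_r$, where
$$\Phi_r=2\operatorname{Re}\big\langle-\tfrac12\Delta U_r+gF(U_r),\,-ig\,\mathcal C_r\big\rangle.$$
The derivative of $F$ is globally Lipschitz. Expanding both terms of $\mathcal C_r(x)$ about $U(x)$, the linear parts cancel, and
$$|\mathcal C_r|\lesssim\int\Gamma_r(y)|\delta_yU|^2dy.$$
Together with the standard bounds on derivatives of $\Gamma_r$, and (5.2), this gives for $r\le R$
$$\|\mathcal C_r\|_{3/2}\lesssim b_r^2,\qquad r^{1/2}\|\nabla U_r\|_3+r\|\Delta U_r\|_3\lesssim b_r,$$
$$\|F(U_r)\|_3\lesssim\|\nabla U_r\|^2\lesssim r^{-1}a_r^2\lesssim r^{-1/2}.$$
Hence $|\Phi_r|\lesssim t^{-1/2}r^{-1}b_r^3+t^{-1}r^{-1/2}b_r^2$. Next,
$$H'=\mathcal D+\frac gt\int_0^R\big(\tfrac34R^{-1/4}r^{-1/4}-\tfrac12r^{-1/2}\big)V_r\,dr+\int_0^R\big(r^{-1/2}-R^{-1/4}r^{-1/4}\big)\Phi_r\,dr.$$
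This is understood in integrated form; the bounds below justify Fubini's theorem.

The weight multiplying $V_r$ has integral zero, so we may replace $V_r$ by $V_r-V_R$. Moreover $gR^{1/2}=\Lambda^{-1}$, and
$$|\partial_rV_r|\lesssim\|U_r\|_3\|\nabla U_r\|_3^2\lesssim\Lambda^{1/3}r^{-1}b_r^2.$$
We conclude that
$$|H'-\mathcal D|\lesssim\int_0^R\big(t^{-1/2}r^{-3/2}b_r^3+t^{-1}r^{-1}b_r^2\big)dr. \tag{5.5}$$

**Absorbing the error.** For $t\in[t_1,t_0]$, put $\ell=t\Lambda^{-2/3}$ and $I_t=[t-\ell,t]\cap[t_1,t_0]$. By (5.4), $\|gU\|_{L^2(I_t;L^3)}\lesssim1$. Lemma 2.1 applied to (5.1), followed by Minkowski's inequality, gives for all $r>0$ and $t'\in I_t$
$$a_r(t')\sim a_r(t),\qquad \|b_r\|_{L^4(I_t)}\lesssim a_r(t).$$
In particular, $\mathcal D(t')\sim\mathcal D(t)$. By (5.5), (5.2) and (5.3), with the right sides evaluated at time $t$,
$$\begin{aligned}\int_{I_t}|H'-\mathcal D|&\lesssim t^{-1/2}\ell^{1/4}\eta^{1/2}\int_0^Rr^{-5/4}a_r^2\,dr+t^{-1}\ell^{1/2}\int_0^Rr^{-1}a_r^2\,dr\\&\lesssim(\eta^{1/2}+\Lambda^{-2/3})\,\ell\,\mathcal D(t).\end{aligned}$$

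Take $\eta$ small and then $\Lambda$ large. If $I_t$ has full length $\ell$, the error is at most $\frac12\int_{I_t}\mathcal D$. In all cases it is at most $C\Lambda^{-2/3}\eta\le\eta/4$. Partition $[t_1,t_0]$ into such intervals, with only the last possibly incomplete. We obtain
$$H(t_1)+\frac12\int_{t_1}^{t_0}\mathcal D\le\frac\eta2.$$
This closes the bootstrap. Thus $H\le\eta$ on $(T_-,t_0]$, and $\int_{T_-}^{t_0}\mathcal D\le\eta$.

If $T_->0$, then (5.4) gives $gU\in L^2L^3$, which suffices.

If $T_-=0$, then as $t\to0$,
$$R^{1/2}\|\nabla U_R\|^2\lesssim t\mathcal D(t)\lesssim\Lambda^{2/3}\int_0^t\mathcal D\to0.$$
Hence $g\|U_R\|_6=o(t^{-3/4})$. Also $g\|U-U_R\|_3\lesssim\eta^{1/2}t^{-1/2}$ by (5.2). Near $t=0$, therefore, $g|U|$ is small in $L^{4/3,\infty}L^6+L^{2,\infty}L^3$. Both pairs are critical, so case 2 of Lemma 2.1 applies.

### 5.2 The upper endpoint

Here we use the mass, as [GSWY] do in the radial case. Put $\Psi(t)=e^{t\Delta}S(t-t_0)U(t_0)$. Then
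$$i\Psi_t+\tfrac12\Delta\Psi=i\Delta\Psi.$$
The difference $v=U-\Psi$ lies in $L^2$ at $t_0$, and hence in $C_tL^2$ by the Strichartz estimates.

For $k\ge\frac12$, dominated convergence gives $\|\Psi\|_{\dot H^k}=o(t^{1/4-k/2})$ as $t\to\infty$. Consequently
$$\|\Psi\|_3=o(1),\qquad g\|\Psi\|_\infty=o(t^{-1}),\qquad\|\Delta\Psi\|+g\|F(\Psi)\|=o(t^{-3/4}).$$
Lemma 2.2 with $\chi=1$ gives
$$\frac d{dt}\|v\|\le o(t^{-1})\|v\|+o(t^{-3/4}).$$
If $T_+<\infty$, then $\|v\|$ stays bounded, and $gU\in L^4L^2+L^2L^3$. If $T_+=\infty$, then $\|v\|=o(t^{1/4})$, so $g|U|$ is small in $L^{4,\infty}L^2+L^{2,\infty}L^3$ near infinity. This proves Proposition 5.1 and Theorem 3. ∎

## 6. Proof of Theorem 4

In this section $p<1$, $0<\alpha<1$ and $1<s<d/2$. Let $B_\ell$ be the ball of radius $\ell$ about $0$. Fix $\chi_0\in C_c^\infty(B_2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $B_1$.

### 6.1 Unbounded amplification

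**Lemma 6.1.** On $\mathbb R/2\pi\mathbb Z$ with normalized measure, let $Z^T$ solve the equation in (2.1) with $g=(T/t)^\alpha$ and $Z^T(T)=(1+e^{ix})/\sqrt2$. Then $\|\partial_xZ^T(0)\|\to\infty$ as $T\to\infty$, the value $+\infty$ being allowed.

*Proof.* By (2.3), the solution exists in $H^1$ on $(0,T]$. It has $\int\rho=1$ and $\int j=\frac12$. The quantity $\mathcal E=E/g-\frac1{m+1}$ is nonnegative, by Jensen's inequality, and nondecreasing. With constants independent of $T$, (2.3) gives
$$K\le Cg,\qquad\int_0^T\frac K{tg}\,dt\le C.$$

Let $b$ be the mean-zero primitive of $\rho-1$, and put $I=\int jb$. Then $|I|\le C\sqrt K\le Cg$ and $b_t=\frac12-j$. By (2.2) and $\rho\Pi\ge j^2$,
$$I'=\int(\Pi+gP)(\rho-1)+\tfrac14\int\rho_x^2-\int j^2+\tfrac14\ge g\int P(\rho)(\rho-1)-2K.$$
Moreover, by convexity,
$$\int(\rho^{m+1}-1)(\rho-1)\ge\int(\rho^m-1)(\rho-1)\ge V-\tfrac1{m+1}.$$
Divide the inequality for $I'$ by $tg$, and integrate over $[1,T]$. After integration by parts, the term containing $I'$ is bounded. Hence $\int_1^T\mathcal E\,dt/t\le C$. By monotonicity and Fatou's lemma,
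$$V(|Z^T(0)|^2)\le\tfrac1{m+1}+\frac C{\log T}. \tag{6.1}$$

Suppose that $Z^T(0)\in H^1$. Since $g$ is integrable at $0$, the usual contraction argument gives a local solution with this initial value, bounded in $H^1$. By Lemma 2.2 it equals $Z^T$. Thus $Z^T(t)\to Z^T(0)$ in $H^{1/2}$, and $Z^T(0)$ has momentum $\frac12$.

If the lemma were false, a sequence $Z^{T_k}(0)$ with $T_k\to\infty$ would converge weakly in $H^1$, and hence uniformly and in $H^{1/2}$. Its limit has mass $1$ and momentum $\frac12$. By (6.1) and strict convexity, the limit has modulus $1$. But then its momentum is its winding number, an integer. This is a contradiction. ∎

**Lemma 6.2.** For every $R>0$ there are a $\Sigma$-solution $Z$ and $h\in\mathbb R^d$ such that
$$\|\delta_hZ(0)\|>R|h|\,\|\nabla f_0\|,\qquad f_0:=\lim_{t\to\infty}S(-t)Z(t)\in\Sigma.$$

*Proof.* Keep $g=(T/t)^\alpha$, and let $U_L$ be the solution on $\mathbb R^d$ with $U_L(T)=\chi_0(x/2L)Z^T(T,x_1)$. Its energy satisfies $E(T)\le CL^d$, with $C$ independent of $T$ and $L\ge1$.

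For fixed $0<t<T$, apply Lemma 2.2 with $\Psi=Z^T$ and $\chi=\chi_0(x/L)$. It gives
$$\|U_L(t)-Z^T(t)\|_{L^2(B_L)}\le C_{t,T}L^{d/2-1}.$$
By (2.4) for both solutions, $L^{-d/2}\|U_L(0)-Z^T(0)\|_{L^2(B_L)}\to0$ as $L\to\infty$. So for $h=h_1e_1$,
$$\liminf_{L\to\infty}L^{-d/2}\|\delta_hU_L(0)\|\ge c_d\|\delta_{h_1}Z^T(0)\|.$$
On the other hand, $\|\nabla U_L(t)\|^2\le2E(T)\le CL^d$ for $t\ge T$.

By Lemma 6.1, we can choose $T$ and $h_1$ so that $\|\delta_{h_1}Z^T(0)\|/|h_1|$ is as large as we wish. Then take $L$ large, and set $Z=T^sU_L$. This solves (2.1) with $g=t^{-\alpha}$, and multiplication by $T^s$ does not affect the desired inequality. ∎

### 6.2 Local stability

**Lemma 6.3.** Given a $\Sigma$-solution $Z$ and $\eta>0$, there is $\eta'\in(0,1)$ with the following property. If $T,\ell\ge1$ and $U$ is a $\Sigma$-solution with
$$\|U(T)-Z(T)\|_{L^2(B_{4\ell})}+\frac1\ell\int_0^T\big(1+\|\nabla Z\|+\|\nabla U\|_{L^2(B_{4\ell})}\big)dt\le\eta', \tag{6.2}$$
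then $\|U(0)-Z(0)\|_{L^2(B_\ell)}\le\eta$.

*Proof.* Lemma 2.2 with $\Psi=0$ and cutoff $\chi_0(x/2\ell)$ gives $\|U(t)\|_{L^2(B_{2\ell})}\le\|Z\|+C$ for $t\le T$.

Put $\chi=\chi_0(x/\ell)$ and fix $t_1\in(0,1)$. On $[t_1,T]$, the function $\chi(U-Z)$ satisfies the hypotheses of Lemma 2.1, with
$$\mathcal V=Cg\,1_{B_{2\ell}}(|U|^p+|Z|^p),\qquad\|e\|_{L^1L^2}\le C_Z\eta'.$$
The pair $(2/\alpha,2/p)$ is critical, and $g\in L^{2/\alpha}(t_1,\infty)$. Therefore, uniformly in $T$ and $\ell$,
$$\|\chi(U-Z)(t_1)\|\le C_{Z,t_1}\eta'.$$

Choose a time-independent $\Psi\in C_c^\infty$ with $\|\Psi-Z(0)\|\le\eta/10$. Then choose $t_1$ so small that
$$\|Z(t_1)-Z(0)\|+\int_0^{t_1}\big(\|\Delta\Psi\|+g\|F(\Psi)\|\big)dt\le\frac\eta{10},\qquad\int_0^{t_1}g\|\Psi\|_\infty^p\,dt\le\log2.$$
Lemma 2.2 on $(0,t_1]$ now gives
$$\|\chi(U(0)-\Psi)\|\le\tfrac25\eta+C_{Z,t_1,\Psi}\,\eta'.$$
Take $\eta'$ sufficiently small. ∎

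### 6.3 The category argument

By (2.4), the map $U(1)\mapsto U(0)$ is continuous from $\Sigma$ to $L^2$. Thus the sets
$$\mathcal A_M=\{U(1)\in\Sigma:\|\nabla U(0)\|\le M\},\qquad M\in\mathbb N,$$
are closed. Since $\|\nabla U(0)\|=\|xu_+\|$, Baire's theorem reduces Theorem 4 to showing that each $\mathcal A_M$ has empty interior. We do this by adding to an arbitrary solution many small, distant copies of the solution in Lemma 6.2.

Fix a $\Sigma$-solution $Y$ and $\varepsilon>0$. Take $Z,h,f_0$ from Lemma 6.2 with $R=4M/\varepsilon$. Put $b=\|\nabla f_0\|$ and $\eta=R|h|b/4$, and let $\eta'$ be given by Lemma 6.3. Choose a nonzero $f\in C_c^\infty$ with $\|f-f_0\|\le\eta'/2$ and $\|\nabla f\|\le2b$. Put $r=b/\|f\|$.

**The perturbation.** We let $\lambda\to0$, and set
$$n=\lfloor\varepsilon^2b^{-2}\lambda^{2-2s}\rfloor.$$
Because $1<s<d/2$, we have $1\ll n\ll\lambda^{-d}$. So we can choose points $x_1,\dots,x_n$ with $3r/\lambda\le|x_k|\le4r/\lambda$ and mutual distances at least $8$. Define
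$$W(t)=S(t)\sum_{k=1}^n\lambda^{s-d/2}f\Big(\frac{x-x_k}\lambda\Big).$$
The summands have disjoint supports at $t=0$. Hence, for small $\lambda$,
$$\|W\|\le\varepsilon\lambda/r,\qquad\|\nabla W\|\le2\varepsilon,\qquad\|xW(1)\|\le7\varepsilon.$$
Let $U$ be the solution with $U(1)=Y(1)+W(1)$. It suffices to prove $\|\nabla U(0)\|>M$ for small $\lambda$.

For $t\ge1$ and every $N$,
$$|S(t)f(x)|\lesssim_N t^{-d/2}\langle x/t\rangle^{-N}. \tag{6.3}$$
Summing over the separated points $x_k$ gives, for $t\ge\lambda^2$,
$$\|W(t)\|_\infty\lesssim\lambda^{2/p}t^{-d/2}\min\big(n,1+(t/\lambda)^d\big)\lesssim\lambda^{2/p}t^{-d/2}+\lambda. \tag{6.4}$$

**The copies evolve linearly until they concentrate.** Set $T=|\log\lambda|$ and $\chi=1-\chi_0(\lambda x/r)$. We claim that
$$\|\chi(U-W)(\lambda^2T)\|=o(\lambda). \tag{6.5}$$
Fix $t_*\in(0,1)$. On $[t_*,1]$, (6.4) gives $\|W\|_\infty\lesssim n\lambda^{2/p}=o(\lambda)$. Interpolating with $L^2$, we get $\|W\|_{2/(1-p)}=o(\lambda)$.

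Apply Lemma 2.1 to $U-Y-W$, with $\mathcal V=Cg(|U|^p+|Y|^p)$ and $e=\mathcal V|W|$. Mass conservation bounds $\mathcal V$ in $L^\infty L^{2/p}$ on this interval. Therefore $\|(U-Y-W)(t_*)\|=o(\lambda)$. Since $xY(t_*)\in L^2$, we also have $\|\chi Y(t_*)\|=o(\lambda)$.

On $[\lambda^2T,t_*]$, apply Lemma 2.2 with $\Psi=W$ and $e=-gF(W)$. By (6.4),
$$\int_{\lambda^2T}^1g\|W\|_\infty^p\,dt\lesssim T^{-1}+\lambda^p\to0,$$
so $\|e\|_{L^1L^2}=o(\lambda)$. Also $|\nabla\chi|\lesssim\lambda$, and $\|\nabla U\|\lesssim t^{-\alpha/2}$ uniformly in $\lambda$. It follows that
$$\limsup_{\lambda\to0}\lambda^{-1}\|\chi(U-W)(\lambda^2T)\|\le Ct_*^{1-\alpha/2},$$
with $C$ independent of $t_*$. Letting $t_*\to0$ proves (6.5).

**Most copies are amplified.** Put $\ell=1/\lambda$ and
$$U_k(t,x)=\lambda^{d/2-s}U(\lambda^2t,x_k+\lambda x).$$
Each $U_k$ is a $\Sigma$-solution. The balls $x_k+B_4$ are disjoint and lie in $\{\chi=1\}$. By (6.3), on the $k$th ball the other copies contribute $O(\lambda^N)$ to $W(\lambda^2T)$, for every $N$. Since $n\lambda^{2s}\sim\lambda^2$, (6.5) gives
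$$\frac1n\sum_k\|U_k(T)-S(T)f\|_{L^2(B_{4\ell})}^2\to0.$$
Also $\|S(T)f-Z(T)\|\le\eta'/2+o(1)$. Finally,
$$\Big(\frac1n\sum_k\|\nabla U_k(t)\|_{L^2(B_{4\ell})}^2\Big)^{1/2}\lesssim\|\nabla U(\lambda^2t)\|\lesssim\lambda^{-\alpha}t^{-\alpha/2}.$$
Thus the integral term in (6.2) has mean $O(\lambda^{1-\alpha}T)=o(1)$ over $k$.

For small $\lambda$, (6.2) therefore holds for at least $n/2$ of the $U_k$. For each of these, Lemmas 6.2 and 6.3 give
$$|h|\,\|\nabla U_k(0)\|_{L^2(B_\ell)}\ge\|\delta_hZ(0)\|_{L^2(B_{\ell-|h|})}-2\eta\ge\tfrac12R|h|b.$$
Undo the scaling and sum over these $k$:
$$\|\nabla U(0)\|^2\ge\frac n2\lambda^{2s-2}\frac{R^2b^2}4\ge\frac{\varepsilon^2R^2}9>M^2.$$
Hence $\mathcal A_M$ has empty interior, and Theorem 4 follows. ∎

## References

- [BFGV] J. Bellazzini, L. Forcella, V. Georgiev, N. Visciglia, *Pseudoconformal characterizations of scattering in weighted Sobolev spaces for non-scaling-invariant mass-subcritical NLS*, arXiv:2611.14390.
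- [BGTV] N. Burq, V. Georgiev, N. Tzvetkov, N. Visciglia, *$H^1$ scattering for mass-subcritical NLS with short-range nonlinearity and initial data in $\Sigma$*, arXiv:2111.07802.
- [C] T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, 2003.
- [CW] T. Cazenave, F. Weissler, *Rapidly decaying solutions of the nonlinear Schrödinger equation*, Comm. Math. Phys. 147 (1992).
- [CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Almost conservation laws and global rough solutions to a nonlinear Schrödinger equation*, Math. Res. Lett. 9 (2002).
- [CET] P. Constantin, W. E, E. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994).
- [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.
- [GSY] Y. Guo, J. Shen, C. Yang, *Global theory for NLS in the weighted spaces I: finite pseudo conformal energy*, arXiv preprint, September 2026.
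- [GSWY] Y. Guo, J. Shen, Y. Wu, C. Yang, *Global theory for NLS in the weighted spaces II: final data problem*, arXiv:2609.37785.
- [JKO] R. Jordan, D. Kinderlehrer, F. Otto, *The variational formulation of the Fokker–Planck equation*, SIAM J. Math. Anal. 29 (1998).
- [KMMV] R. Killip, S. Masaki, J. Murphy, M. Visan, *Large data mass-subcritical NLS: critical weighted bounds imply scattering*, NoDEA 24 (2017), arXiv:1606.01512.
- [K] A. Kolesnikov, *On Sobolev regularity of mass transport and transportation inequalities*, Theory Probab. Appl. 57 (2013).
- [Ma] S. Masaki, *A sharp scattering condition for focusing mass-subcritical nonlinear Schrödinger equation*, Commun. Pure Appl. Anal. 14 (2015).
- [Mc] R. McCann, *A convexity principle for interacting gases*, Adv. Math. 128 (1997).
- [NO] K. Nakanishi, T. Ozawa, *Remarks on scattering for nonlinear Schrödinger equations*, NoDEA 9 (2002).
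- [Se] D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).
- [SW] J. Shen, Y. Wu, *Global well-posedness for the defocusing 3D quadratic NLS in the sharp critical space*, preprint, 2024.
- [T] Y. Tsutsumi, *Scattering problem for nonlinear Schrödinger equations*, Ann. Inst. H. Poincaré Phys. Théor. 43 (1985).
- [TY] Y. Tsutsumi, K. Yajima, *The asymptotic behavior of nonlinear Schrödinger equations*, Bull. Amer. Math. Soc. 11 (1984).
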